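\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\sgn}{sgn}

\title[The Rechester--Rosenbluth law]{The Rechester--Rosenbluth law for Vlasov--Fokker--Planck equations in chaotic magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider charged particles that stream along the lines of a random chaotic magnetic field, undergo Fokker--Planck collisions and diffuse weakly across the field. We prove the law predicted by Rechester and Rosenbluth for their effective cross-field diffusivity, with sharp constants and uniformly in the collision frequency. The collisionless and collisional predictions turn out to be the two ends of one formula, which involves the flux transmitted by a slab of logarithmic width. We also obtain the law for anisotropic heat conduction. The proof combines an anisotropic hypocoercive estimate, which yields relaxation and a corrector, with a sharp determination of the length over which field lines are forgotten.

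\medskip
\noindent\textsc{MSC2020 subject classifications:} 35Q84, 82D10, 35B27, 60K37, 37H15.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper studies how a very weak dissipative mechanism is amplified by a conservative motion that dominates it. Our motivation is the loss of confinement in a plasma whose magnetic field lines are chaotic.

In a strong magnetic field the diffusivity $\chi_\parallel$ along field lines exceeds the diffusivity $\chi_\perp$ across them by many orders of magnitude. If the lines are straight, transport across the field has the size of $\chi_\perp$. In a chaotic field each line performs a random walk, with a diffusion coefficient $D$ per unit length, and nearby lines separate with a Lyapunov exponent $\Lambda>0$. In 1978 Rechester and Rosenbluth \cite{RR} predicted that the effective cross-field diffusivity $\kappa$ then hardly depends on $\chi_\perp$:
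\begin{equation}\label{RR}
\kappa\approx
\begin{cases}
D\,v_{\rm th}&\text{for long mean free paths,}\\
D\,\chi_\parallel/L&\text{for short mean free paths,}
\end{cases}
\qquad L\approx\frac1{2\Lambda}\ln\frac{\chi_\parallel}{\chi_\perp},
\end{equation}
where $v_{\rm th}$ is the thermal speed. This is a standard estimate of electron transport in tokamaks with broken flux surfaces and in clusters of galaxies \cite{CC}. It has been rederived and discussed many times by scaling arguments and statistical closures \cite{KP,KOK,Isi,Wang}. We know of no proof of it, even as an order of magnitude.

The mathematical results we are aware of address other questions. For a uniform field, Herda and Rodrigues \cite{HR} showed that collisions restore equilibrium along field lines while a nontrivial state persists across them. Return to equilibrium in a given field is proved in \cite{Kar}, and a planar strong-field limit in \cite{BV}. For heat conduction, Drivas, Ginsberg and Grayer \cite{DGG} treat fields that are fibered, or nearly fibered, by invariant surfaces, and variational bounds for irregular fields are given in \cite{HHP}. Finally, random incompressible flows mix passive scalars exponentially fast and dissipate them in logarithmic time \cite{BBP,BCG,CIS}. In that setting the flow is run once, forward. Here the role of time is played by the coordinate along the field, and particles move back and forth through the same environment, undoing most of their displacement. \emph{We prove \eqref{RR} with sharp constants, and we determine the crossover between its two regimes.}

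\subsection{Our kinetic model and its environment}

Let $\T=\R/\Z$. We denote by $x\in\T^2$ the transverse position, by $z\in\R$ the longitudinal one and by $v\in\R$ the parallel velocity. The symbols $\nabla$ and $\Delta$ act on $x$ only. The magnetic field is $(b(x,z),1)$, and
\[
X=\partial_z+b\cdot\nabla
\]
is the derivative along its lines. We use the Langevin model of the physics literature on the problem (see for instance \cite{Wang}),
\begin{equation}\label{SDE}
\dd z=v\,\dd t,\qquad \dd x=v\,b(x,z)\,\dd t+\sqrt{2\eps}\,\dd W,\qquad \dd v=-\nu v\,\dd t+\sqrt{2\nu}\,\dd B,
\end{equation}
where $W$ and $B$ are independent Brownian motions. Here $\nu>0$ is the collision frequency, $v_{\rm th}=1$, $\chi_\parallel=1/\nu$ and $\chi_\perp=\eps>0$. Let $M$ be the standard Gaussian density. The distribution function $hM$ obeys the Vlasov--Fokker--Planck equation
\begin{equation}\label{VFP}
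\partial_th+vXh=\nu\cQ h+\eps\Delta h,\qquad \cQ=\partial_v^2-v\partial_v .
\end{equation}

The field is random, with a correlation length equal to one. Namely $b(x,z)=b_n(x,z-n)$ for $n\le z<n+1$, where the blocks $(b_n)_{n\in\Z}$ are independent and identically distributed. Let $\phi_{z,z'}$ be the flow of $\dd x/\dd z=b(x,z)$ from $z$ to $z'$, lifted to $\R^2$. We assume throughout:
\begin{itemize}
\item[(H1)] $b_0$ is smooth and compactly supported in $\T^2\times(0,1)$, each of its derivatives is bounded by a deterministic constant, $\operatorname{div}_xb_0=0$ and $\int_{\T^2}b_0\,\dd x=0$;
\item[(H2)] for every $y\in\T^2$, $b_0(\cdot+y,\cdot)$ has the same law as $b_0$;
\item[(H3)] the closed subgroup of $SL_2(\R)$ generated by the support of the law of $\nabla\phi_{0,1}(0)$ is not compact and preserves no finite union of lines.
\end{itemize}
No smallness of $b$ is required. An example is
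\[
b_0(x,z)=\big(a_1(z)\sin2\pi(x_2-\xi_2),\ a_2(z)\sin2\pi(x_1-\xi_1)\big),
\]
where $\xi$ is uniform on $\T^2$ and $a_1,a_2$ are bump functions with disjoint supports and nonzero integrals. For this field the subgroup in (H3) is $SL_2(\R)$.

By (H2), $\nabla\phi_{0,n}(x)$ is a product of $n$ independent identically distributed matrices. Furstenberg's theory \cite[Part A, Chapters II--III]{BL}, applied to their transposes, gives $\Lambda>0$ such that
\begin{equation}\label{Furst}
\frac1n\,\E\ln\big|\nabla\phi_{0,n}(0)^{\mathsf T}\xi\big|\longrightarrow\Lambda\qquad\text{uniformly for }|\xi|=1 .
\end{equation}
The reflected field $-b(x,-z)$, whose block maps are the inverses of those of $b$, satisfies the same assumptions with the same $\Lambda$. We fix a unit vector $\be\in\R^2$ and set
\[
f=\be\cdot b,\qquad D=\tfrac12\,\E\,|\be\cdot\phi_{0,1}(0)|^2 .
\]
We have $D>0$, since otherwise $\nabla\phi_{0,1}(0)^{\mathsf T}$ would fix $\be$. We also set
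\[
\eta=\eps(1+\nu),\qquad L=\frac1{2\Lambda}\ln\frac1\eta,\qquad\theta=\nu+\frac1\nu .
\]

A random function of $(x,z,v)$ is \emph{stationary} if translating $z$ by one amounts to shifting the sequence $(b_n)$. For such functions we use the scalar product
\[
\langle g,h\rangle=\E\int_{\T^2\times(0,1)\times\R}g\,h\,M(v)\,\dd x\,\dd z\,\dd v
\]
and the associated norm $\|\cdot\|$. We denote by $\cC$ the space of smooth stationary functions each of whose derivatives is bounded by $Ce^{C|v|}$, for some deterministic $C$.

\subsection{Main analytical results}

For $b=0$, transverse fluctuations survive for a time $1/\eps$. Our first result shows that chaos reduces this time to $\theta L^2$ at most. It also gives a meaning to $\kappa$.

\begin{theorem}[Relaxation]\label{th:relax}
There exist $\eta_0,c,C>0$, depending only on the law of $b_0$, such that the following holds whenever $\eta\le\eta_0$. If $h_0\in\cC$ satisfies $\int_{\T^2}h_0\,\dd x=0$ and $|h_0|+|\partial_vh_0|+|Xh_0|\le1+|v|$, then the solution of \eqref{VFP} starting from $h_0$ satisfies
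\[
\|h(t)\|\le C\exp\Big(-c\min\Big\{\frac t{\theta L^2},\Big(\frac t\theta\Big)^{1/3}\Big\}\Big).
\]
Moreover, let \eqref{SDE} start from the law $M\,\dd x\,\dd z\,\dd v$ on $\T^2\times(0,1)\times\R$, and lift $x_t$ to $\R^2$. Then the limit
\[
\kappa=\lim_{t\to\infty}\frac{\E\,|\be\cdot(x_t-x_0)|^2}{2t}
\]
exists, where $\E$ averages over the field, the starting point and the noises.
\end{theorem}

To describe $\kappa$ we need one function, which does not depend on the field. Consider $\dd y=v\,\dd t$, $\dd v=-v\,\dd t+\sqrt2\,\dd B$. For $0<y<\tau$, let $p_\tau(y,v)$ be the probability that the position reaches $\tau$ before $0$, starting from $(y,v)$. The quantity
\[
J(\tau)=\int_\R v\,p_\tau(y,v)M(v)\,\dd v
\]
does not depend on $y$. It is the flux transmitted by a slab $\tau$ mean free paths wide when a Maxwellian enters it from one side. By Lemma~\ref{l:slab}, $J$ is continuous and positive on $[0,\infty)$, with
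\begin{equation}\label{Jlim}
J(0)=(2\pi)^{-1/2},\qquad \lim_{\tau\to\infty}\tau J(\tau)=1 .
\end{equation}

\begin{theorem}[Rechester--Rosenbluth law]\label{th:main}
As $\eta\to0$, uniformly with respect to $\nu\in(0,\infty)$,
\[
\kappa=(1+o(1))\;2D\,J(2\nu L).
\]
In particular $\kappa\sim\sqrt{2/\pi}\,D$ if $\nu L\to0$, and
\[
\kappa\sim\frac{D\chi_\parallel}{L}\sim\frac{2\Lambda D\,\chi_\parallel}{\ln(\chi_\parallel/\chi_\perp)}\qquad\text{if }\nu L\to\infty .
\]
\end{theorem}

The same construction applies to the heat equation $\partial_th=X^2h+\eta\Delta h$, for which $\chi_\parallel=1$ and $\chi_\perp=\eta$. Its effective conductivity in the direction $\be$ is
\[
\kappa_{\rm heat}=\inf\big\{\|f+Xu\|^2+\eta\|\be+\nabla u\|^2\ ;\ u\in\cC\text{ independent of }v\big\}.
\]

\begin{theorem}[Heat conduction]\label{th:heat}
As $\eta\to0$, $\kappa_{\rm heat}\sim 2\Lambda D/\ln(1/\eta)$.
\end{theorem}

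Let us say where the arguments come from. Our starting point is the idea of \cite{HR}: a hypocoercive functional in the sense of \cite{Vil}, with weights tuned to the direction and to the collision frequency, controls the derivative along the field without any global Poincar\'e inequality. We take over the parallel part of that functional, with the same powers of $\nu$ and with $X$ as parallel derivative. In \cite{HR} this control gives a partial equilibrium. For chaotic lines it gives full transverse relaxation, through a weak Poincar\'e inequality in the spirit of \cite{RW,GW}. The passage from a corrector to a diffusivity is classical \cite{KLO}. Deriving decay in a weak Sobolev norm of negative order from expansion on average is an idea of DeWitt and Dolgopyat \cite{DD}; see also \cite{BBP}. We give a direct proof of the sharp version that we need. A sharp logarithmic dissipation time was obtained for toral automorphisms in \cite{FW}. The main new step is the construction of Section~\ref{s:main}, which reduces the problem to a slab with absorbing walls.

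\subsection*{Structure of the paper}

Section~\ref{s:heur} explains the formula on formal grounds. Section~\ref{s:lines} identifies $L$ as the dissipation length along field lines. We prove Theorem~\ref{th:relax} in Section~\ref{s:hypo}, and Theorems~\ref{th:main} and~\ref{th:heat} in Section~\ref{s:main}. Section~\ref{s:persp} discusses what is left open. Two technical lemmas are proved in the appendices.

\section{Heuristic considerations}\label{s:heur}

No proof relies on this section. A particle that goes through a block is displaced in the direction $\be$ by an amount of variance $2D$. If it comes back on the same field line, the displacement is cancelled. However, collisions move it by about $\sqrt\eta$ per unit length across the field. Seen from a block at distance $t$, this error has size $\sqrt\eta\,e^{\Lambda t}$. It is negligible for $t<L$ and macroscopic for $t>L$.

A block is therefore forgotten when the particle leaves the slab of width $2L$ centered on it. It contributes a new independent displacement each time the particle goes through the whole slab. Summed over the blocks and the two directions, such crossings occur at the rate $2J(2\nu L)$. The variance thus grows like $4DJt$, which is Theorem~\ref{th:main}.

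To turn this into a proof we solve approximately the corrector equation $-\cL u=vf$, where
\[
\cL=vX+\nu\cQ+\eps\Delta
\]
is the generator of \eqref{SDE}. We look for $u$ in the form $\int w(t,v)\,e^{tX}f\,\dd t$. For $|t|<L$ the operator $\eps\Delta$ should be negligible, so that $w$ solves $v\partial_tw=\nu\cQ w$ with a unit jump at $t=0$. Beyond $|t|=L$, transverse diffusion should absorb whatever leaves the slab and reflect nothing.

\section{Dissipation along field lines}\label{s:lines}

\subsection{Growth of frequencies}

Let $H^s$ be the space of functions on $\T^2$ with zero mean and finite norm $\|g\|_{H^s}^2=\sum_{k\neq0}|k|^{2s}|\hat g(k)|^2$. Let $\beta$ be a deterministic bound for the operator norm of $\nabla b$.

Given a deterministic piecewise constant function $\alpha\ge0$ and $z\le z'$, let $S_{z,z'}g$ be the value at $z$ of the solution of
\[
XU+\alpha(z)\Delta U=0,\qquad U(\cdot,z')=g .
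\]
Then $S_{z,z'}g=\E_W[g\circ\phi^\alpha_{z,z'}]$, where $\phi^\alpha$ is the flow of $\dd x=b\,\dd z+\sqrt{2\alpha}\,\dd W$ and $\E_W$ averages over the noise. This flow preserves area. Since the noise is additive, its derivatives obey deterministic bounds, and in particular $|(\nabla\phi^\alpha_{z,z'})^{\pm1}|\le e^{\beta(z'-z)}$. By duality and interpolation, for $0\le s\le1$,
\begin{equation}\label{det}
\begin{gathered}
\|S_{z,z'}\|_{H^{\pm s}\to H^{\pm s}}\le e^{\beta s(z'-z)},\\
\|S_{z,z+1}\|_{H^0\to H^s}+\|S_{z,z+1}\|_{H^{-s}\to H^0}\le C(\inf\alpha)^{-s/2}.
\end{gathered}
\end{equation}
For the second line with $s=1$, the energy identity gives a point of $(z,z+1)$ at which $\|\nabla U\|_{L^2}^2\le\|g\|_{L^2}^2/(2\inf\alpha)$, and the first line propagates this bound to $z$.

\begin{proposition}\label{p:freq}
For every $\delta'>0$ there exist $s\in(0,1)$, $\alpha_0>0$ and $C$ such that, if $\alpha\le\alpha_0$, $z\le z'$ and $g$ depends on the field only through $b_{\lfloor z'\rfloor}$, then
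\[
\E\|S_{z,z'}g\|_{H^{\pm s}}^2\le Ce^{2s(\delta'\pm\Lambda)(z'-z)}\,\E\|g\|_{H^{\pm s}}^2 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a Markov kernel.} Let $e_k(x)=e^{2\pi ik\cdot x}$. For an integer $N\geq1$ and $k,k'\in\Z^2\setminus\{0\}$ put
\[
P_N^\alpha(k,k')=\E\,\big|\widehat{e_k\circ\phi^\alpha_{0,N}}(k')\big|^2 ,
\]
where $\E$ also averages over the noise. Composition with $\phi^\alpha_{0,N}$ is unitary on $H^0$, so this kernel is doubly stochastic. By (H2), conjugating $\phi^\alpha_{0,N}$ by a translation does not change its law. Averaging over translations removes the cross terms, so that for deterministic $g$
\begin{equation}\label{diag}
\E\,\big|\widehat{g\circ\phi^\alpha_{0,N}}(k')\big|^2=\sum_k|\hat g(k)|^2P_N^\alpha(k,k').
\end{equation}
By independence of the blocks, it follows that $P_N^0=(P_1^0)^N$.

Let $k_N$ have the law $P^\alpha_N(k,\cdot)$, write $E_k^\alpha$ for its expectation, and set $Y_N=\ln(|k_N|/|k|)$. Composition with $\phi^\alpha_{0,N}$ has norm at most $e^{\beta N}$ on $H^{\pm1}$, hence
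\begin{equation}\label{UI}
E_k^\alpha e^{2|Y_N|}\le2e^{2\beta N}.
\end{equation}

\emph{Step 2: limits at fixed $N$.} For $y\in\R^2$,
\[
E_k^\alpha e^{2\pi iy\cdot k_N/|k|}=\E\int_{\T^2}\exp\Big(2\pi ik\cdot\big[\phi^\alpha_{0,N}(x+y/|k|)-\phi^\alpha_{0,N}(x)\big]\Big)\dd x .
\]
Let $\sup\alpha\to0$, $|k|\to\infty$ and $k/|k|\to\xi$. The second derivatives of $\phi^\alpha_{0,N}$ are bounded, and $\nabla\phi^\alpha_{0,N}\to\nabla\phi_{0,N}$ in probability. Hence $k_N/|k|$ converges in law to $\nabla\phi_{0,N}(0)^{\mathsf T}\xi$, and by \eqref{UI}
\begin{equation}\label{WKB}
E_k^\alpha Y_N\longrightarrow\E\ln|\nabla\phi_{0,N}(0)^{\mathsf T}\xi| .
\end{equation}
This includes the case $\alpha\equiv0$. If instead $k$ is fixed, then $E_k^\alpha Y_N\to E_k^0Y_N$, again by \eqref{UI}.

\emph{Step 3: low frequencies are transient.} By \eqref{Furst} and \eqref{WKB} there are $N_0$ and a finite set $\Gamma$ such that $d(k)=E_k^0Y_{N_0}$ satisfies $|d(k)-N_0\Lambda|\le\delta'N_0/4$ outside $\Gamma$. The kernel $P=P^0_{N_0}$ is a contraction of $\ell^2$. By the mean ergodic theorem, $m^{-1}\sum_{i<m}P^i1_\Gamma$ converges in $\ell^2$, hence uniformly, to some $\varphi\ge0$ with $P\varphi=\varphi$.

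If $\varphi\ne0$, the set where $\varphi$ is maximal is finite and the chain cannot leave it. For $k$ in this set,
\[
\E|\nabla\phi_{0,mN_0}(0)^{\mathsf T}k|^2=E^0_k|k_{mN_0}|^2
\]
stays bounded as $m\to\infty$, which contradicts \eqref{Furst}. Thus $\varphi=0$. Since $E_k^0Y_{mN_0}=\sum_{i<m}P^id(k)$ and $d$ is bounded, we find $N=mN_0$ such that $|E_k^0Y_N-N\Lambda|\le\delta'N/2$ for all $k$.

\emph{Step 4: conclusion.} Any sequence of frequencies has a subsequence that is constant or tends to infinity with a limiting direction. So Step 2 provides $\alpha_0$ such that $|E_k^\alpha Y_N-N\Lambda|\le3\delta'N/4$ for all $k$ and all $\alpha\le\alpha_0$. By \eqref{UI} and Taylor's formula, for $s$ small,
\[
E_k^\alpha e^{\pm2sY_N}\le1\pm2sE_k^\alpha Y_N+C_Ns^2\le e^{2s(\delta'\pm\Lambda)N}.
\]
Jensen's inequality and \eqref{diag} then give, for integers $n$ and deterministic $g$,
\[
\E\|S_{n,n+N}g\|_{H^{\pm s}}^2\le e^{2s(\delta'\pm\Lambda)N}\|g\|_{H^{\pm s}}^2 .
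\]
We iterate this from right to left, using independence. The remaining pieces at both ends are handled by \eqref{det}.
\end{proof}

We draw a first consequence, for $\alpha\equiv\eta$ small and $T\ge2$. Take $\delta'=\Lambda/2$ and write $S_{z,z+T}=S_{z,z+1}S'S_{z+T-1,z+T}$. The Hilbert--Schmidt norm of $S':H^1\to H^{-s}$ has mean square
\[
\sum_k|k|^{-2}\,\E\|S'e_k\|_{H^{-s}}^2\le Ce^{-s\Lambda T}\sum_k|k|^{-2-2s}.
\]
The last sum is finite. Bounding the two outer factors by \eqref{det}, we obtain
\begin{equation}\label{op}
\E\|S_{z,z+T}\|^2_{H^0\to H^0}\le C\eta^{-2}e^{-cT}.
\end{equation}

\subsection{The dissipation length}

Fix $\delta\in(0,1/2)$ and $r\in(0,1]$, and set
\[
\ell=(1-\delta)L .
\]
Given $\alpha_*\in[r\eta,\eta/r]$, let $\alpha(t)=\eta$ for $|t|\le\ell$ and $\alpha(t)=\alpha_*$ for $|t|>\ell$. We define stationary functions $F_t(x,z)$, $t\in\R$, by
\begin{equation}\label{F}
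\partial_tF_t=XF_t+\sgn(t)\,\alpha(t)\Delta F_t,\qquad F_0=f .
\end{equation}
The equation is parabolic in both directions away from $t=0$. For $t\ge0$ we have $F_t(\cdot,z)=S_{z,z+t}f(\cdot,z+t)$, where the diffusivity at the point $z'$ is $\alpha(z+t-z')$. Negative $t$ corresponds to the reflected field. Each $F_t$ belongs to $\cC$ and has zero mean in $x$. For $|t|\le\ell$ it does not depend on $\alpha_*$.

\begin{proposition}\label{p:F}
There are $c,C>0$, depending on $\delta$ and $r$, such that for $\eta$ small:
\begin{itemize}
\item[(i)] If $|t-t'|\ge2$, then $\langle F_t,F_{t'}\rangle=0$. For any bounded compactly supported function $a$,
\[
\Big\|\int a(t)F_t\,\dd t\Big\|^2\le4\int a(t)^2\|F_t\|^2\,\dd t ,
\]
and the same holds for $\nabla F_t$ and $\Delta F_t$. Moreover $\int_\R\langle F_t,f\rangle\,\dd t\to2D$ as $\eta\to0$.
\item[(ii)] $\int_\R\alpha(t)\|\nabla F_t\|^2\,\dd t\le\|f\|^2$.
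\item[(iii)] $\int_{-\ell}^\ell\big(\eta\|\nabla F_t\|^2+\|\eta\Delta F_t\|^2\big)\,\dd t\le C\eta^c$.
\item[(iv)] $\int_{|t|>\ell}\|F_t\|^2\,\dd t\le4\delta L\|f\|^2+C$, and $\|F_t\|\to0$ as $|t|\to\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) By symmetry we may assume $t\ge1$ and $t'\le t-2$. Fix $z$ and let $n=\lfloor z+t\rfloor$. Then $F_t(\cdot,z)=S_{z,n}g$, where $g=S_{n,z+t}f(\cdot,z+t)$ depends only on $b_n$. By (H2), $\E g$ is constant in $x$. Since $g$ has zero mean in $x$, $\E g=0$. Neither $S_{z,n}$ nor $F_{t'}(\cdot,z)$ depends on $b_n$. This proves orthogonality, also for derivatives in $x$, and the inequality follows by Cauchy--Schwarz.

The same argument applies to $e^{tX}f$, which is the limit of $F_t$ as $\eta\to0$, locally uniformly in $t$. The displacements of a field line in distinct blocks are independent and centered, with variance $2D$ in the direction $\be$. Computing $\|\int_0^Ze^{tX}f\,\dd t\|^2$ in two ways as $Z\to\infty$ gives $\int_\R\langle e^{tX}f,f\rangle\,\dd t=2D$.

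(ii) This is the energy identity for \eqref{F}.

For the last two items it suffices to treat $t\geq0$. We use Proposition~\ref{p:freq} with $\delta'=\delta\Lambda/2$, and note that $\eta=e^{-2\Lambda L}$.

(iii) The map $g\mapsto(\sqrt\eta\,\nabla e^{t(X+\eta\Delta)}g)_{0<t<1}$, with values in $L^2$, has norm at most $1$ on stationary functions in $H^0$ and at most $C\sqrt\eta$ on those in $H^1$. By interpolation its norm on $H^s$ is at most $C\eta^{s/2}$. Applying it to $F_n$ for integers $0\le n\le\ell$ and summing,
\[
\eta\int_0^\ell\|\nabla F_t\|^2\,\dd t\le C\eta^se^{2s(\Lambda+\delta')\ell}\le C\eta^{s\delta/2}.
\]
The bound on $\eta\Delta F_t$ follows by integrating
\[
\frac\eta2\frac{\dd}{\dd t}\|\nabla F_t\|^2+\|\eta\Delta F_t\|^2\le\beta\eta\|\nabla F_t\|^2 .
\]

(iv) By \eqref{det} and Proposition~\ref{p:freq}, for $t\ge1$,
\[
\|F_t\|^2\le C\eta^{-s}e^{-2s(\Lambda-\delta')t}\le Ce^{-2s(\Lambda-\delta')(t-(1+\delta)L)},
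\]
because $(1-\delta/2)(1+\delta)\ge1$. For $\ell\le t\le(1+\delta)L$ we use $\|F_t\|\le\|f\|$.
\end{proof}

\section{Anisotropic hypocoercive estimates}\label{s:hypo}

On $\cC$ the operator $X$ is skew-symmetric, and
\[
-\langle\cL g,g\rangle=\cD(g):=\nu\|\partial_vg\|^2+\eps\|\nabla g\|^2 .
\]
The semigroup $e^{t\cL}$ of \eqref{SDE} preserves $\cC$. Indeed, the derivatives of the stochastic flow with respect to its starting point are at most exponential in $\sup_{s\le t}|v_s|$, and $v_s-e^{-\nu s}v_0$ is a Gaussian process. All the integrations by parts below are thus legitimate. If $R$ denotes the reflection $v\mapsto-v$, the adjoint of $\cL$ is $R\cL R$, and \eqref{VFP} is the equation $\partial_th=R\cL Rh$. So it is enough to study $e^{t\cL}$.

The dissipation $\cD$ does not see the derivative along the field. Following \cite{HR}, we recover it with the functional
\[
\cE(h)=\|h\|^2+\gamma_1\|\partial_vh\|^2+\gamma_2\|Xh\|^2-2\gamma_3\langle\partial_vh,Xh\rangle ,
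\]
where, for some $\zeta\in(0,1)$,
\[
\gamma_1=\zeta\min\{\nu,1\},\qquad\gamma_2=\zeta^2\min\{\nu,\nu^{-2}\},\qquad\gamma_3=\zeta^{7/4}\min\{\nu,\nu^{-1}\}.
\]

\begin{lemma}\label{l:hypo}
There is $\zeta$, depending only on $\beta$, such that for all $\nu,\eps>0$ and $h\in\cC$
\[
\|h\|^2\le\cE(h)\le\|h\|^2+2\cD^+(h),\qquad\text{where }\ \cD^+(h)=\cD(h)+\gamma_3\|Xh\|^2,
\]
and $\frac{\dd}{\dd t}\cE(e^{t\cL}h)\le-\cD^+(e^{t\cL}h)$.
\end{lemma}

The proof is given in Appendix~\ref{a:hypo}.

\begin{proof}[Proof of Theorem~\ref{th:relax}]
Let $h=e^{t\cL}h_0$. It has zero mean in $x$, since that mean solves a closed equation. Also $|h|\le2+|v|$, since $\E|v_t|\le|v_0|+1$. Put $\Sigma_\sigma=e^{\sigma(X+\eta\Delta)}$, acting at fixed $v$. For $T\ge2$, the energy identity for $\Sigma_\sigma^*$ gives
\[
\|h\|^2-\langle\Sigma_Th,h\rangle=-\int_0^T\langle(X+\eta\Delta)h,\Sigma_\sigma^*h\rangle\,\dd\sigma\le\big(T\|Xh\|+\sqrt{T\eta}\,\|\nabla h\|\big)\|h\| .
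\]
By \eqref{op} and the pointwise bound on $h$, we have $\|\Sigma_Th\|^2\le C\eta^{-2}e^{-cT}$. Since $1/\gamma_3\le C\theta$ and $\eta\le2\theta\eps$, we obtain the weak Poincar\'e inequality
\[
\cE(h)\le C\theta T^2\,\cD^+(h)+C\eta^{-2}e^{-cT}.
\]
There is a constant $C_1$ such that $\eta^{-2}\le e^{cT/2}$ for $T\ge C_1L$. For such $T$, Lemma~\ref{l:hypo} and Gr\"onwall's lemma give
\[
\cE(h(t))\le Ce^{-ct/(\theta T^2)}+Ce^{-cT/2}.
\]
The choice $T=\max\{C_1L,(t/\theta)^{1/3}\}$ proves the decay estimate.

This estimate applies to a multiple of $vf$. Hence $u_T=\int_0^Te^{t\cL}(vf)\,\dd t$, which belongs to $\cC$, converges in norm to some $u_*$, and
\[
-\cL u_T=vf-e^{T\cL}(vf)\longrightarrow vf .
\]
Therefore $\cD(u_T-u_{T'})\to0$ as $T,T'\to\infty$, and
\begin{equation}\label{kappa0}
\kappa_0:=\langle u_*,vf\rangle=\cD(u_*).
\end{equation}

Let $Z_t=(x_t,z_t,v_t)$. Since $\langle\cL g,1\rangle=0$ on $\cC$, we have $\E\,g(Z_t)^2=\|g\|^2$ for stationary $g$. We apply It\^o's formula to $u_T$ and let $T\to\infty$ to get
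\[
\be\cdot(x_t-x_0)=u_*(Z_0)-u_*(Z_t)+\sqrt{2\nu}\int_0^t\partial_vu_*\,\dd B+\sqrt{2\eps}\int_0^t(\be+\nabla u_*)\cdot\dd W .
\]
The first two terms are bounded in $L^2$. Since $\nabla u_*$ has zero mean, the martingale has variance $2t(\eps+\cD(u_*))$. So $\kappa$ exists and $\kappa=\eps+\kappa_0$.
\end{proof}

\section{Mathematical justification of the law}\label{s:main}

\subsection{Approximate correctors}

The function $u^\dagger=-Ru_*$ satisfies $-\cL^*u^\dagger=vf$ and $\langle u^\dagger,vf\rangle=\cD(u^\dagger)=\kappa_0$. Suppose that $u,g_1,g_2,\varrho\in\cC$ satisfy
\begin{equation}\label{resid}
vf+\cL u=\nu\cQ g_1+\eps\Delta g_2+\varrho .
\end{equation}
Taking the scalar product with $u^\dagger$ gives
\begin{equation}\label{dual}
|\kappa_0-\langle u,vf\rangle|\le\sqrt{\kappa_0}\,\big(\nu\|\partial_vg_1\|^2+\eps\|\nabla g_2\|^2\big)^{1/2}+\|u_*\|\,\|\varrho\| .
\end{equation}

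Let $w(t,v)$ be smooth in $v$, with derivatives of polynomial growth. Assume that it is piecewise smooth in $t$, continuous except at $t=0$, and independent of $t$ on each of the half-lines $\pm t\ge\ell$. For $T>\ell$ set $u=\int_{-T}^Tw(t,v)F_t\,\dd t$. By \eqref{F} and an integration by parts in $t$,
\begin{equation}\label{ident}
\begin{aligned}
v\,[w]\,f+\cL u={}&\int_{-T}^T(\nu\cQ w-v\partial_tw)F_t\,\dd t\\
&+\int_{-T}^T\big(\eps-\sgn(t)\alpha(t)v\big)w\,\Delta F_t\,\dd t+\big[vwF_t\big]_{t=-T}^{t=T},
\end{aligned}
\end{equation}
where $[w]=w(0^+,v)-w(0^-,v)$ and $\partial_tw$ is taken away from $t=0$.

The last term will be our $\varrho$. It tends to zero as $T\to\infty$ by Proposition~\ref{p:F}(iv), and all our other bounds will be uniform in $T$. Thus the last term of \eqref{dual} may be dropped. If the flux $j=\int vw(t,v)M\,\dd v$ does not depend on $t$ for $|t|\le\ell$, then Proposition~\ref{p:F}(i) gives
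\begin{equation}\label{flux}
\langle u,vf\rangle=(2D+o(1))\,j .
\end{equation}

To prove Theorem~\ref{th:main} it suffices to consider a sequence of parameters along which $\eta\to0$ and $\nu L\to\mu\in[0,\infty]$. Since $\eps(1+\nu L)\le\eta(1+L)\to0$, the properties of $J$ show that $\eps=o(J(2\nu L))$. So we may replace $\kappa$ with $\kappa_0$. In what follows, constants without subscript are independent of $\delta$ and of the parameter $\rho$ introduced below. The symbol $o(1)$ refers to the limit along the sequence at fixed $\delta$ and $\rho$.

\subsection{The collisional regime}

Assume $\mu=\infty$. We take $\alpha_*=\eta$ and
\[
w(t,v)=w_0(t)+\frac v{2\nu\ell},\qquad w_0(t)=\Big(\frac{\sgn t}2-\frac t{2\ell}\Big)1_{|t|\le\ell}.
\]
Then $[w]=1$ and $j=1/(2\nu\ell)$. Since $\cQ v=-v$, we have $\nu\cQ w=v\partial_tw$ for $0<|t|<\ell$. Hence \eqref{ident} takes the form \eqref{resid} with
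\begin{align*}
g_1&=\frac v\nu\int_{-\ell}^\ell\sgn(t)\,w_0\,\eta\Delta F_t\,\dd t+\frac v{2\nu\ell}\int_{\ell<|t|<T}F_t\,\dd t,\\
g_2&=\int_{-\ell}^\ell w_0F_t\,\dd t+\frac v{2\nu\ell}\int_{-T}^T\big(1-\sgn(t)(1+\nu)v\big)F_t\,\dd t .
\end{align*}
By Proposition~\ref{p:F},
\[
\nu\|\partial_vg_1\|^2\le\frac{C_\delta\eta^c}\nu+\frac{C\delta L+C_\delta}{\nu\ell^2},\qquad
\eps\|\nabla g_2\|^2\le\frac{C_\delta\eta^c}{1+\nu}+\frac{C(1+\nu)}{(\nu\ell)^2}.
\]
As $\ell\eta^c\to0$, $\ell\to\infty$ and $\nu\ell\to\infty$, the sum of these terms is at most $(C\delta+o(1))/(\nu\ell)$. By \eqref{dual} and \eqref{flux}, the number $\mathsf x=\nu\ell\kappa_0$ satisfies
\[
|\mathsf x-D|\le\sqrt{\mathsf x}\,(C\delta+o(1))^{1/2}+o(1).
\]
Since $\delta$ is arbitrary, $\nu L\kappa_0\to D$. By \eqref{Jlim}, this is the claim.

\subsection{Long mean free paths}

Assume $\mu<\infty$, so that $\nu\to0$. Now the boundary condition of the slab matters at leading order. Particles with velocity $v$ should be absorbed with the diffusivity $\eps/|v|$ per unit length, and we approximate this by finitely many values.

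Fix $\rho>0$. By Lemma~\ref{l:slab} there is a smooth function $q:[-1,1]\times\R\to[0,1]$, with derivatives of polynomial growth, such that $v\partial_yq=\mu\cQ q$ and the following holds. With
\[
j=-\int vq(y,v)M\,\dd v,\qquad\psi_+=1-q(1,\cdot),\qquad\psi_-=-q(-1,\cdot),
\]
the number $j$ is independent of $y$, and
\begin{equation}\label{inflow}
|j-J(2\mu)|\le\rho,\qquad\sum_\pm\int_{\pm v<0}|v|\,\psi_\pm^2M\,\dd v\le\rho .
\end{equation}
We also choose a finite smooth partition of unity $(\chi_i)$ on $\R$, with each $\chi_i$ constant near $\pm\infty$, and numbers $\omega_i>0$ such that
\begin{equation}\label{part}
\sum_i\int\chi_i\,\frac{(\omega_i-|v|)^2}{\omega_i}\,M\,\dd v\le\rho .
\end{equation}
For instance, with $n$ large, take $\omega_i=i/n$ for $1\le i\le n^2$. Let $\chi_i$ be supported in $\{||v|-\omega_i|\le2/n\}$ for $i<n^2$, and let the last function be supported in $\{|v|\ge n-2/n\}$.

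Let $F^i$ be the solution of \eqref{F} with $\alpha_*=\eps/\omega_i$. These values lie in $[r\eta,\eta/r]$ for some $r$ depending on $\rho$. For $|t|\le\ell$ all the $F^i_t$ coincide, and we write $F_t$ for them. Set
\[
w(t,v)=\begin{cases}1_{t>0}-q(t/\ell,v),&|t|\le\ell,\\ \psi_\pm(v),&\pm t>\ell,\end{cases}
\qquad u=\sum_i\int_{-T}^T\chi_i(v)\,w(t,v)\,F^i_t\,\dd t .
\]
Then \eqref{flux} holds. For $0<|t|<\ell$ we have $\nu\cQ w-v\partial_tw=(\mu/\ell-\nu)\cQ q$. We apply \eqref{ident} to each $\chi_iw$ and sum over $i$. This gives \eqref{resid} with
\begin{align*}
g_1&=\Big(\frac\mu{\nu\ell}-1\Big)\int_{-\ell}^\ell q(t/\ell,v)F_t\,\dd t+\sum_{i,\pm}\chi_i\psi_\pm\int_{\ell<\pm t<T}F^i_t\,\dd t,\\
g_2&=\int_{-\ell}^\ell\big(1-\sgn(t)(1+\nu)v\big)wF_t\,\dd t+\sum_{i,\pm}\chi_i\psi_\pm\Big(1\mp\frac v{\omega_i}\Big)\int_{\ell<\pm t<T}F^i_t\,\dd t .
\end{align*}
By Proposition~\ref{p:F}(i) and (iv), and since $\nu\ell\to(1-\delta)\mu$,
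\[
\nu\|\partial_vg_1\|^2\le C_\rho\Big(\frac{(\mu-\nu\ell)^2}{\nu\ell}+\nu\delta L\Big)+C_{\rho,\delta}\,\nu\le C_\rho\,\mu\delta+o(1).
\]

The first term of $g_2$ contributes $o(1)$ to $\eps\|\nabla g_2\|^2$, by Proposition~\ref{p:F}(iii). For the second, Proposition~\ref{p:F}(ii) gives $\eps\int_{|t|>\ell}\|\nabla F^i_t\|^2\,\dd t\le\omega_i\|f\|^2$. At fixed $v$ we use Jensen's inequality for the weights $\chi_i(v)$, and then Proposition~\ref{p:F}(i). We obtain
\[
\eps\|\nabla g_2\|^2\le C\sum_{i,\pm}\int\chi_i\,\psi_\pm^2\,\frac{(\omega_i\mp v)^2}{\omega_i}\,M\,\dd v+o(1).
\]
Now
\[
\frac{(\omega_i\mp v)^2}{\omega_i}=\frac{(\omega_i-|v|)^2}{\omega_i}+4|v|\,1_{\pm v<0}.
\]
Since $|\psi_\pm|\le1$, \eqref{inflow} and \eqref{part} give $\eps\|\nabla g_2\|^2\le C\rho+o(1)$. Altogether, by \eqref{dual},
\[
|\kappa_0-2DJ(2\mu)|\le\sqrt{\kappa_0}\,\big(C\rho+C_\rho\,\mu\delta+o(1)\big)^{1/2}+2D\rho+o(1).
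\]
We pass to the limit along the sequence, then let $\delta\to0$, and finally $\rho\to0$. This gives $\kappa_0\to2DJ(2\mu)$. As $J$ is continuous and positive, the proof of Theorem~\ref{th:main} is complete.\qed

\subsection{Heat conduction}

\begin{proof}[Proof of Theorem~\ref{th:heat}]
Take $\alpha_*=\eta$. By Duhamel's formula and Proposition~\ref{p:F}(iii), $\|F_t-e^{tX}f\|\le C_\delta\sqrt\ell\,\eta^{c/2}$ for $|t|\le\ell$. Hence
\begin{equation}\label{var}
\Big\|\int_{-\ell}^\ell F_t\,\dd t\Big\|^2=4D\ell\,(1+o(1)).
\end{equation}
For $u=\int w_0F_t\,\dd t$, with $w_0$ as above,
\[
f+Xu=\frac1{2\ell}\int_{-\ell}^\ell F_t\,\dd t-\int_{-\ell}^\ell\sgn(t)\,w_0\,\eta\Delta F_t\,\dd t .
\]
By \eqref{var} and Proposition~\ref{p:F}(i) and (iii), it follows that $\kappa_{\rm heat}\le(1+o(1))D/\ell$.

For the lower bound, set $G=\int_{-T}^TF_t\,\dd t$ and $G'=\int_{-T}^T\sgn(t)F_t\,\dd t$. Then $XG=F_T-F_{-T}-\eta\Delta G'$. For any admissible $u$,
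\[
\langle f,G\rangle=\langle f+Xu,G\rangle+\eta\langle\nabla u,\nabla G'\rangle+\langle u,F_T-F_{-T}\rangle .
\]
The left side is $2D+o(1)$, and the last term vanishes as $T\to\infty$. By \eqref{var} and Proposition~\ref{p:F},
\[
\|G\|^2+\eta\|\nabla G'\|^2\le4DL\,\big(1+C\sqrt\delta+o(1)\big).
\]
Since $\|\nabla u\|\le\|\be+\nabla u\|$, the Cauchy--Schwarz inequality gives
\[
(2D+o(1))^2\le4DL\,\big(1+C\sqrt\delta+o(1)\big)\,\kappa_{\rm heat}.
\]
We conclude by letting $\delta\to0$ in both bounds.
\end{proof}

\section{Extensions and perspectives}\label{s:persp}

\subsubsection*{Other environments}
Independence of the blocks and translation invariance enter only through \eqref{op} and Proposition~\ref{p:F}. We expect approximate versions of both, and hence the same law, for random fields with rapidly decaying correlations and for deterministic uniformly hyperbolic fields. We have not proved this. Fields in which chaotic regions coexist with islands are outside our framework.

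\subsubsection*{Full kinetic models}
We have taken the gyro-averaged model \eqref{SDE} as our starting point. It ignores the mirror force, magnetic drifts and self-consistent fields. Deriving it from the six-dimensional equation, over the time scales that matter here, is a separate problem.

\subsubsection*{Rates and large Kubo numbers}
The law of the field is fixed in our theorems, and we give no rate for the $o(1)$. The other regimes discussed in \cite{KP,Isi} correspond to joint limits in which the amplitude of $b$ grows as $\eta\to0$. They would require estimates that are uniform in this amplitude.

\appendix

\section{Hypocoercivity: proof of Lemma~\ref{l:hypo}}\label{a:hypo}

We have $\gamma_3^2=\zeta^{1/2}\gamma_1\gamma_2$, $\gamma_1\le\nu$ and $\gamma_2\le\gamma_3$. This gives the two bounds on $\cE$.

Let $h$ solve $\partial_th=\cL h$. Since $X$ commutes with $vX$ and with $\cQ$,
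\[
\partial_t\partial_vh=\cL\partial_vh+Xh-\nu\partial_vh,\qquad\partial_tXh=\cL Xh+\eps[X,\Delta]h .
\]
From $[\partial_i,X]=\partial_ib\cdot\nabla$ and the skew-symmetry of $X$ we get
\[
\langle[X,\Delta]h,g\rangle=\sum_{i,j}\big\langle(\partial_ib_j+\partial_jb_i)\partial_ih,\partial_jg\big\rangle ,
\]
so that $\eps|\langle[X,\Delta]h,g\rangle|\le2\beta\,\cD(h)^{1/2}\cD(g)^{1/2}$. Write $\cD(\cdot,\cdot)$ for the bilinear form of $\cD$. Then
\begin{align*}
\tfrac12\tfrac{\dd}{\dd t}\|h\|^2&=-\cD(h),\\
\tfrac12\tfrac{\dd}{\dd t}\|\partial_vh\|^2&=-\cD(\partial_vh)-\nu\|\partial_vh\|^2+\langle Xh,\partial_vh\rangle,\\
\tfrac12\tfrac{\dd}{\dd t}\|Xh\|^2&=-\cD(Xh)+\eps\langle[X,\Delta]h,Xh\rangle,\\
\tfrac{\dd}{\dd t}\langle\partial_vh,Xh\rangle&=\|Xh\|^2-2\cD(\partial_vh,Xh)-\nu\langle\partial_vh,Xh\rangle+\eps\langle[X,\Delta]h,\partial_vh\rangle .
\end{align*}
Define nonnegative numbers by
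\[
n_0^2=\cD(h),\qquad n_1^2=\gamma_1\cD(\partial_vh),\qquad n_2^2=\gamma_2\cD(Xh),\qquad n_3^2=\gamma_3\|Xh\|^2 .
\]
The four identities yield
\[
\frac12\frac{\dd\cE}{\dd t}\le-\sum_{i=0}^3n_i^2+\frac{\gamma_1+\nu\gamma_3}{\sqrt{\nu\gamma_3}}\,n_0n_3+\frac{2\gamma_3}{\sqrt{\gamma_1\gamma_2}}\,n_1n_2+2\beta\sqrt{\gamma_2}\,n_0n_2+\frac{2\beta\gamma_3}{\sqrt{\gamma_1}}\,n_0n_1 .
\]
For every $\nu>0$, the four coefficients are at most $\zeta^{1/8}+\zeta^{7/8}$, $2\zeta^{1/4}$, $2\beta\zeta$ and $2\beta\zeta^{5/4}$ respectively. For $\zeta$ small the right side is therefore at most $-\frac12\sum n_i^2\le-\frac12\cD^+(h)$.\qed

\section{Transmission through a slab}\label{a:slab}

\begin{lemma}\label{l:slab}
The function $J$ is well defined and extends to a continuous positive function on $[0,\infty)$ satisfying \eqref{Jlim}. For every $\mu\ge0$ and $\rho>0$ there is a smooth solution $q:[-1,1]\times\R\to[0,1]$ of $v\partial_yq=\mu\cQ q$, with derivatives of polynomial growth, that satisfies \eqref{inflow}.
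\end{lemma}

\begin{proof}
The function $p_\tau$ is bounded and harmonic for a diffusion that satisfies H\"ormander's bracket condition. It is therefore a smooth solution of
\begin{equation}\label{slab}
v\partial_yp+\cQ p=0
\end{equation}
in $(0,\tau)\times\R$, by hypoellipticity \cite{Hor}. Near a point $(y_0,v_0)$ with $|v_0|$ large, the variables $|v_0|(y-y_0)$ and $|v_0|(v-v_0)$ turn \eqref{slab} into a uniformly parabolic equation whose coefficients have bounded derivatives. So the derivatives of $p_\tau$ grow at most polynomially in $v$, locally uniformly in $y$. For any solution $p$ with such growth, the flux $j(p)=\int vpM\,\dd v$ is independent of $y$, since $\int\cQ p\,M\,\dd v=0$.

Fix $v>0$. As $y\to0$, with probability tending to one, the velocity started from $\pm v$ stays within $v/2$ of its initial value during the time $2y/v$. Hence, uniformly in $\tau>y$,
\begin{equation}\label{exit}
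p_\tau(y,-v)\to0,\qquad p_\tau(\tau-y,v)\to1\qquad(y\to0).
\end{equation}
Taking $y=\tau/2$ gives $J(\tau)\to\int_0^\infty vM\,\dd v=(2\pi)^{-1/2}$ as $\tau\to0$. For $v\ge1$, $p_\tau(y,v)$ is bounded below by the probability that the velocity stays above $1/2$ during the time $2\tau$, which is positive. Letting $y\to0$ shows that $J(\tau)>0$.

If $d$ solves \eqref{slab} and has derivatives of polynomial growth, then
\[
\frac12\frac{\dd}{\dd y}\int vd^2M\,\dd v=\int|\partial_vd|^2M\,\dd v\ge\Big(\int\partial_vd\;M\,\dd v\Big)^2=j(d)^2 .
\]
Let $p$ be such a solution on the closed slab $[0,\tau]\times\R$. We integrate this inequality for $d=p-p_\tau$ over $[y,\tau-y]$ and let $y\to0$. By \eqref{exit},
\begin{equation}\label{stab}
2\tau\,|j(p)-J(\tau)|^2\le\int_{v<0}|v|\,p(0,v)^2M\,\dd v+\int_{v>0}v\,(1-p(\tau,v))^2M\,\dd v .
\end{equation}
The choice $p=(y+v)/\tau$ gives $J(\tau)=\tau^{-1}+O(\tau^{-3/2})$. For $p=p_{\tau+2\sigma}(\cdot+\sigma,\cdot)$, the right side of \eqref{stab} tends to zero as $\sigma\to0$, uniformly in $\tau$, by \eqref{exit}. This proves that $J$ is continuous.

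Finally, for $\mu>0$ we take
\[
q(y,v)=p_{2\mu+2\sigma}\big(\sigma+\mu(1+y),-v\big).
\]
It solves $v\partial_yq=\mu\cQ q$ and has $j=J(2\mu+2\sigma)$. For $\sigma$ small, \eqref{inflow} follows from \eqref{exit} and the continuity of $J$. For $\mu=0$ we take a smooth function of $v$ alone, with values in $[0,1]$, equal to $1_{v<0}$ outside a small neighborhood of $0$.
\end{proof}

\end{document}
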